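\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\QH}{\mathbb{Q}_{H}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\textsc{An Almost Linear Bound for the Roots of Unity on a Curve}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\small
\textbf{Abstract.} Let $u$ and $v$ be rational functions of degree at most $d$ on a complex curve of genus $g$, multiplicatively independent modulo constants, and let $S$ be the set of their zeros and poles. We prove that $u$ and $v$ are both roots of unity at no more than $c(\eps)(2g-2+|S|)\,d^{\eps}$ points. Hence a curve of degree $d$ and geometric genus $g$ in an algebraic torus has $O_{\eps}((d+g)^{1+\eps})$ torsion points, unless it is a torsion coset. This is optimal up to $\eps$. The previous bounds were quadratic in $d$, even for rational curves.

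\textbf{Keywords.} Roots of unity $\cdot$ Torsion points on curves $\cdot$ Unlikely intersections

\textbf{Mathematics Subject Classification.} 11G30 $\cdot$ 14G05 $\cdot$ 11U10
\end{quote}

\section{Introduction and the statements of main results}

Throughout, $\mu_{\infty}$ denotes the group of complex roots of unity, and $X$ is a smooth connected projective curve of genus $g$ over $\C$.

\begin{defn}
A pair $(u,v)$ of nonzero rational functions on $X$ is \emph{admissible} if $u^{a}v^{b}$ is nonconstant for every $(a,b)\in\Z^{2}\setminus\{0\}$. For such a pair, let $S$ be the set of zeros and poles of $u$ and $v$, and put
\[
\chi:=2g-2+|S|,\qquad d:=\max(\deg u,\deg v),\qquad Z(u,v):=\{P\in X:u(P),v(P)\in\mu_{\infty}\}.
\]
\end{defn}

The set $Z(u,v)$ is finite by a theorem of Ihara, Serre and Tate \cite{Lang}. Three examples indicate what its size should depend on.

\begin{example}\label{ex}\leavevmode
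\begin{itemize}
\item Let $M$ be a M\"obius transformation not of the form $cz^{\pm1}$. The pair $(z,M(z))$ has $\chi\leq2$. Fu's classification of projectively equivalent tuples of roots of unity \cite{Fu} shows that the largest value of $|Z(z,M(z))|$ is $14$.
\item If $M$ attains this value, then $(z,M(z^{k}))$ has $d=k$, $\chi=2k$ and $|Z|=14k$.
\item Replacing $(u,v)$ by $(u^{k},v^{k})$ multiplies $d$ by $k$, but changes neither $\chi$ nor $Z(u,v)$.
\end{itemize}
\end{example}

Beukers and Smyth \cite{BS} proved that an irreducible curve in $\Gm^{2}$, other than a torsion coset, has at most $22V$ torsion points, where $V$ is the area of its Newton polygon. This bound is quadratic in the degree, and it does not see the genus. The bounds of Ostafe \cite{Os} and of Pakovich and Shparlinski \cite{PS} for the number of such points on a rational curve are also quadratic. We show that, apart from a factor $d^{\eps}$, the count is linear in $\chi$.

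\begin{thm}\label{main}
For every $\eps>0$ there is a constant $c(\eps)$ such that every admissible pair on every curve satisfies
\[
|Z(u,v)|\leq c(\eps)\,\chi\,d^{\eps}.
\]
\end{thm}

In particular, two rational functions of degree at most $d$ on $\mathbb{P}^{1}$ that form an admissible pair are both roots of unity at $O_{\eps}(d^{1+\eps})$ points. By Example \ref{ex}, the exponent $1$ cannot be lowered, either here or on $\chi$. No field of definition enters the statement, and each branch through a singular torsion point of the image of $(u,v)$ is counted. We do not know whether the factor $d^{\eps}$ can be removed, and our proof gives no explicit value for $c(\eps)$.

The genus was brought into this subject by Corvaja and Zannier \cite{CZ1}. They showed that on a curve of degree $d$ and genus $g$ over a number field $k$, the order of a single torsion point is $O_{k,\eps}((d\sqrt{d+g})^{1+\eps})$. Theorem \ref{main} gives the right exponent, and it gives it for all the torsion points together.

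\begin{thm}\label{curves}
Let $\mathcal{C}\subseteq\Gm^{n}$ be an irreducible complex curve of degree $d$ and geometric genus $g$ that is not a torsion coset. Then $\mathcal{C}$ has $O_{\eps}((d+g)^{1+\eps})$ torsion points. If $\mathcal{C}$ is defined over a number field $k$, each of them has order $O_{\eps}(([k:\Q](d+g))^{1+\eps})$. The constants depend only on $\eps$.
\end{thm}

We also obtain an almost linear form of the theorem of Ailon and Rudnick \cite{AR}.

\begin{thm}\label{gcd}
For every admissible pair there is an effective divisor $E$ on $X\setminus S$ of degree $O_{\eps}(\chi d^{\eps})$ such that
\[
\min\{\ord_{P}(u^{a}-1),\ord_{P}(v^{b}-1)\}\leq\ord_{P}E\qquad\text{for all }a,b\geq1\text{ and }P\notin S.
\]
In particular, if $f_{1},f_{2}\in\C[T]$ are nonconstant, multiplicatively independent and of degree at most $d$, then all the polynomials $\gcd(f_{1}^{a}-1,f_{2}^{b}-1)$ divide one nonzero polynomial of degree $O_{\eps}(d^{1+\eps})$.
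\end{thm}

For $a=b=1$, Corvaja and Zannier \cite[Corollary 2.3]{CZ2} bound the number of common zeros by $O((d^{2}\chi)^{1/3})$. For curves in abelian varieties, Dolce and Zucconi \cite{DZ} recently proved bounds for multiplicities and torsion points that are polylogarithmic in the degree. Their dependence on the genus is unspecified, and their torsion bound assumes a field of definition of bounded degree.

Like Pila and Zannier \cite{PZ}, we take logarithms and count rational points on analytic arcs by the determinant method of Bombieri and Pila \cite{BP}. Two obstacles arise. First, we have no useful bound for the orders of the points, hence none for their heights. We get around this by conjugating the whole configuration by a random automorphism of $\C$. Second, an arc may be extremely close to an algebraic curve, and then no local zero estimate is strong enough. We treat all such arcs at once by applying the Riemann--Hurwitz formula to a function built from the osculating curves.

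Section \ref{prelim} collects the tools. Theorem \ref{main} is proved in Section \ref{proof}, and the other two theorems in Section \ref{apps}.

\section{Preliminaries}\label{prelim}

\subsection{Logarithmic coordinates}

For an admissible pair, put
\[
x=\frac{\log u}{2\pi i},\qquad y=\frac{\log v}{2\pi i},\qquad\gamma=\frac{dy}{dx}.
\]
The functions $x$ and $y$ are defined on $X\setminus S$ up to adding integers. The differentials $dx$ and $dy$ have at most simple poles, all in $S$, so each has at most $\chi$ zeros.

\begin{lem}\label{basic}\leavevmode
\begin{enumerate}
\item[(i)] We have $|S|\geq3$. Hence $\chi\geq1$, $g\leq\chi$ and $|S|\leq3\chi$.
\item[(ii)] The rational function $\gamma$ is nonconstant and has degree at most $\chi$. For $i\geq1$, the rational function $d^{i}y/dx^{i}$ has degree $O_{i}(\chi)$.
\item[(iii)] Local branches of $x$ and $y$ are algebraically independent over $\C$.
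\item[(iv)] If a disc of radius $R$ in the $x$-plane embeds in $X\setminus S$, with $x$ as coordinate, then $|\gamma|=O(d/R)$ at its center.
\end{enumerate}
\end{lem}

\begin{proof}
The divisors of $u$ and $v$ are linearly independent and have degree $0$. This gives (i). It also shows, by taking residues, that $\gamma$ is nonconstant. The rest of (ii) follows from $\deg(d\varphi/dx)\leq2\deg\varphi+\chi$. The periods of $(x,y)$ form a lattice of rank $2$, which is Zariski dense in $\C^{2}$. A polynomial relation survives analytic continuation, so (iii) follows. In (iv), $v$ takes each value at most $d$ times on the disc, so the image of $y$ contains no horizontal segment of length $d+1$. By Landau's theorem, that image contains a disc of radius $R|\gamma|/16$.
\end{proof}

\subsection{Branched coverings of a disc}

\begin{lem}\label{RH}
Let $Y$ be a compact Riemann surface. Let $h$ be either a nonconstant rational function on $Y$, or a primitive of a nonzero meromorphic differential with periods in a lattice $\Lambda\subset\C$, viewed as a map from the complement of its poles to $\C/\Lambda$. Take finitely many disjoint discs in the target. Then each component $\Omega$ of their preimage is a branched covering of one of them, of finite degree $k_{\Omega}$. Moreover, $\sum_{\Omega}(k_{\Omega}-1)$ is at most the number of critical points of $h$, counted with multiplicity.
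\end{lem}

\begin{proof}
In the first case $h$ is proper. In the second case the metric $|dh|$ is complete, so $\Omega$ is a covering away from the finitely many critical values. By completeness again, each component over a small punctured disc around a critical value is a punctured neighborhood of a point. The monodromy group is therefore transitive and generated by finitely many permutations of finite support, so the degree is finite. In both cases, if $\Omega$ contains $r$ critical points, its Euler characteristic is $k_{\Omega}-r$, and this is at most $1$.
\end{proof}

\subsection{Moderate and negligible numbers}

Theorem \ref{main} will be proved by contradiction, in an ultrapower with respect to a nonprincipal ultrafilter on $\mathbb{N}$; see \cite{Go}. This saves us from tracking a long chain of exponents. We omit the stars, so that $\Z$, $\R$, $\C$, curves, holomorphic functions and finite sets are understood internally. Classical theorems apply to them by transfer. Fix an infinite real number $H>0$.

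\begin{defn}
A number $z$ is \emph{moderate} if $|z|\leq H^{C}$ for some standard $C$. It is \emph{negligible} if $|z|\leq H^{-C}$ for every standard $C$. A finite set is \emph{large} if it has at least $H^{c}$ elements for some standard $c>0$. We write $\QH$ for the field of quotients of moderate integers, and we put $\delta:=H^{-\log H}$.
\end{defn}

These notions are external. The number $\delta$ is negligible, while $\log(1/\delta)$ is moderate. The moderate numbers modulo the negligible ones form a field $\mathbb{K}$, Robinson's asymptotic field \cite{LR}.

From now on, $C$ is a standard constant that may change from line to line, and $A\ll B$ means $|A|\leq CB$. Degrees of polynomials and lengths of tuples are standard unless we say otherwise. We use two principles.
\begin{itemize}
\item \emph{Uniformity.} An internal finite family of real numbers has a maximum, and so does a continuous function on a compact set. Thus, if every member or value is moderate, or non-negligible, or $\ll1$, then one standard constant works for all of them.
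\item \emph{Saturation.} Countably many internal sets have a common point if any finitely many of them do.
\end{itemize}

\subsection{Counting zeros}

For a disc $\Delta$, we write $t\Delta$ for the concentric disc of $t$ times the radius, and $N(f,\Delta)$ for the number of zeros of $f$ in $\Delta$, with multiplicity.

\begin{lem}\label{jensen}
Let $\Delta$ have moderate, non-negligible radius. Let $f\not\equiv0$ and $\Phi=(\Phi_{1},\dots,\Phi_{n})$ be holomorphic on the closed disc $10\Delta$, and let $G=\lambda\cdot\Phi=\sum\lambda_{i}\Phi_{i}$ with $|\lambda_{i}|\leq2$. Assume that on $10\Delta$:
\begin{enumerate}
\item[(a)] $H^{-C}|f|\leq\|\Phi\|\leq H^{C}\max_{0\leq i\leq n}|f^{(i)}|$;
\item[(b)] the mean value of $\log(\|\Phi\|/|G|)$ is $\ll\log H$;
\item[(c)] $G$ is constant, or takes each value at most $p$ times with $p$ moderate.
\end{enumerate}
Then $N(f,\Delta)\ll\log H+N(G,2\Delta)$.
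\end{lem}

\begin{proof}
Rescale so that $\Delta$ is the unit disc, and write $M_{\varphi}(t)$ for the maximum modulus of $\varphi$ on $t\Delta$. Since $\log(\|\Phi\|/|G|)$ is bounded below, (b) also holds on every subdisc of radius at least $1$.

Put $T=\log(M_{G}(9)/M_{G}(1))$, and suppose that $G$ is nonconstant. Truncate $\log|G|$ at the levels $\log M_{G}(1)$ and $\log M_{G}(9)$. The truncation equals its minimum on $\Delta$. By the maximum principle, it equals its maximum on a continuum joining $|z|=9$ to $|z|=10$. Its Dirichlet integral is therefore $\gg T^{2}$. By (c), this integral is at most $2\pi pT$. So $T$ is moderate, as it is when $G$ is constant.

Subharmonicity of $\log\|\Phi\|$, with (a) and (b), gives $M_{f}(8)\leq H^{C}M_{G}(9)$. Cauchy's estimates and (a) give $M_{G}(1)\leq H^{C}M_{f}(2)$. Hence $\log(M_{f}(8)/M_{f}(2))$ is moderate. By Jensen's formula, $f$ has moderately many zeros in $7\Delta$. By the Borel--Carath\'eodory inequality, $f$ is the corresponding Blaschke product times $e^{\varphi}$, with $\varphi'$ moderate on $3\Delta$. Thus, at a point of $2\Delta$ at distance $t$ from the zeros,
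\[
|f^{(i)}/f|\leq H^{C}\max(1,1/t)^{i}\qquad(0\leq i\leq n).
\]
As there are moderately many zeros, the mean of $\log^{+}(1/t)$ over $2\Delta$ is $\ll\log H$. Together with (a) and (b), this shows that the mean of $|\log|f/G||$ over $2\Delta$ is $\ll\log H$. Take a standard smooth function $0\leq\psi\leq1$ that is supported in $2\Delta$ and equals $1$ on $\Delta$. Then
\[
2\pi\big(N(f,\Delta)-N(G,2\Delta)\big)\leq\int(\nabla^{2}\psi)\log|f/G|\ll\log H.\qedhere
\]
\end{proof}

Condition (b) holds for almost every $\lambda$.

\begin{lem}\label{lambda}
Let $\lambda_{1},\dots,\lambda_{n}$ be independent random variables, each uniform in $[1,2]$ or in $i[1,2]$.
\begin{enumerate}
\item[(i)] For $z\in\C^{n}\setminus\{0\}$ and $t>0$, the probability that $|\lambda\cdot z|\leq t\|z\|$ is $\ll t$.
\item[(ii)] Given at most $H^{2}$ pairs $(\Delta,\Phi)$ with $\Phi\not\equiv0$, condition (b) of Lemma \ref{jensen} holds for all of them with probability $1-O(1/H)$.
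\end{enumerate}
\end{lem}

\begin{proof}
For (i), vary only the $\lambda_{i}$ for which $|z_{i}|$ is largest. By (i), the mean of $(\|\Phi\|/|G|)^{1/2}$ over $10\Delta$ has expectation $\ll1$. So it exceeds $H^{3}$ with probability $\ll H^{-3}$. Now (ii) follows from the concavity of the logarithm.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

It is enough to prove the following statement.

\begin{prop}\label{weak}
For every $\eps>0$ there is a constant $c$ such that, for every admissible pair, every finite set $Z\subseteq Z(u,v)$ satisfies $|Z|\leq c\,\chi\max(|Z|,d)^{\eps}$.
\end{prop}

To see this, let $X_{0}$ be the normalization of the image of $(u,v)$, and let $k$ be the degree of $X\to X_{0}$. Passing from $X_{0}$ to $X$ multiplies $|Z(u,v)|$ by at most $k$, and multiplies $\chi$ by at least $k$. So we may assume that $X=X_{0}$. Then $g\leq(d-1)^{2}$ and $|S|\leq4d$, so $\chi\leq2d^{2}$. Proposition \ref{weak} with $\eps=1/2$ gives $|Z|=O(d^{4})$. With a general $\eps$, it then gives $|Z|=O_{\eps}(\chi d^{4\eps})$.

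Suppose that Proposition \ref{weak} fails for some $\eps$. A sequence of counterexamples with $c\to\infty$ defines an internal admissible pair and an internal finite set $Z\subseteq Z(u,v)$. The number $H:=\max(|Z|,d)$ is infinite, and
\begin{equation}\label{contra}
|Z|>\chi H^{\eps}.
\end{equation}
In particular, $\chi\leq H$. We use the terminology of Section \ref{prelim} for this $H$.

After choosing a Galois conjugate in Section \ref{galois}, we cover $Z$ by discs in Section \ref{discs}. In Section \ref{rich} we attach an algebraic curve $Q=0$ to each disc that contains many points. The cases $\deg Q=1$ and $\deg Q\geq2$ need different arguments, which occupy Sections \ref{lines} and \ref{nonlinear}.

\subsection{A generic Galois conjugate}\label{galois}

The two \emph{angles} of a point $P\in Z$ are $x(P)$ and $y(P)$. We regard them as elements of $\Q/\Z$, or of $[0,1)$. Let $N_{0}$ be the least common multiple of their orders, and let $s$ be uniformly distributed in $(\Z/N_{0}\Z)^{\times}$. Some automorphism of $\C$ raises the $N_{0}$-th roots of unity to the power $s$. Conjugating $(X,u,v,Z)$ by it multiplies all the angles by $s$, and preserves $g$, $\chi$, $d$ and $|Z|$.

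A moderate integral combination of angles lies in $\QH$ exactly when it has moderate order modulo $1$. Hence the $\QH$-linear relations among the angles, taken modulo $\QH$, do not depend on $s$.

\begin{lem}\label{equi}
Let $\theta$ be a $k$-tuple of angles. Let $w_{1},\dots,w_{l}\in\Z^{k}$ be orthogonal to every moderate $\nu\in\Z^{k}$ with $\nu\cdot\theta\in\QH$. If $\varphi:(\R/\Z)^{k}\to[0,1]$ has a moderate Lipschitz constant, then
\[
\mathbb{E}\,\varphi(s\theta)-\mathbb{E}\int_{[0,1]^{l}}\varphi(s\theta+t_{1}w_{1}+\dots+t_{l}w_{l})\,dt
\]
is negligible.
\end{lem}

\begin{proof}
For every standard $A$, Fej\'er means approximate $\varphi$ within $H^{-A}$ by a trigonometric polynomial of moderate degree with bounded coefficients. So it suffices to treat a character with moderate frequency $\nu$. If $\nu$ is orthogonal to all the $w_{i}$, the two terms agree. Otherwise the second term is $0$, and the order $q$ of $\nu\cdot\theta$ is not moderate. The first term is then a normalized Ramanujan sum. Its modulus is at most $1/|(\Z/q\Z)^{\times}|\leq2/\sqrt{q}$, which is negligible.
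\end{proof}

\begin{defn}
For a polynomial $p\in\QH[T]$ and a standard integer $B\geq1$, the associated \emph{strip} is the set of $(x,y)\in\R^{2}$ with
\[
|x|,\,|y|,\,|p'(x)|\leq H^{B},\qquad|p''(x)|\geq H^{-B},\qquad|y-p(x)|\leq H^{-10B}.
\]
A point of $Z$ \emph{lies in} the strip if its pair of angles does so modulo $\Z^{2}$.
\end{defn}

\begin{prop}\label{generic}
After conjugation by a suitable $s$, the following hold.
\begin{enumerate}
\item[(a)] The field $F$ generated over $\QH$ by the angles contains no nonzero negligible element.
\item[(b)] For every strip, the angles of the points of $Z$ lying in it span a finite-dimensional vector space over $\QH$.
\end{enumerate}
\end{prop}

\begin{proof}
We define countably many internal events, each of probability at most $1/H$, outside which (a) and (b) hold. Saturation then provides $s$.

(a) Call a tuple $\theta$ of angles \emph{independent} if its entries and $1$ are linearly independent over $\QH$. Every element of $F$ is a quotient of two values $R(\theta)$, where $\theta$ is independent and $R$ is a polynomial with moderate integer coefficients. So it suffices to make $R(s\theta)$ non-negligible for all such $\theta$ and all $R\neq0$. Here $s\theta$ is taken in $[0,1)^{k}$.

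Let $\deg R\leq n$. The subset of $[-1,2]^{k}$ on which $|R|\leq t$ has measure $\ll t^{1/n}$ \cite{BG}. Let $\varphi$ equal $1$ on the image in the torus of $\{z\in[0,1]^{k}:|R(z)|\leq H^{-C}\}$, and let it decay linearly to $0$ at distance $H^{-C}$. Apply Lemma \ref{equi} with the standard basis as the $w_{i}$. We find that for every standard $A$ there is a standard $C$ with
\begin{equation}\label{small}
\Pr\big(|R(s\theta)|\leq H^{-C}\big)\leq H^{-A-1}.
\end{equation}

Now fix a standard $n$. Consider all pairs $(\theta,R)$, independent or not, in which $\theta$ has length at most $n$, and $R\neq0$ has degree at most $n$ and height at most $H^{n}$. There are at most $H^{A}$ of them, with $A$ standard. For each pair, take the least positive integer $C$ satisfying (\ref{small}), if there is one. The union of the resulting events is internal and has probability at most $1/H$. For independent $\theta$ this least $C$ is standard, as required.

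(b) Given a strip, relax each of its defining inequalities by a factor of $2$. We claim that every coset of a circle subgroup of $(\R/\Z)^{2}$ meets the image of the relaxed strip in a set of relative measure at most $H^{-2}$.

Indeed, a nonvertical line meets the relaxed strip over $\ll1$ intervals of the $x$-axis. Each has length $\ll H^{-9B/2}$, by the lower bound on $|p''|$. By the upper bound on $|p'|$, the intersection has length $\ll H^{-7B/2}$. This is also true for vertical lines. A coset with primitive direction $w$ has length $\|w\|$, and $\ll H^{B}\|w\|$ of the lines above it meet the relaxed strip. So the relative measure is $\ll H^{-5B/2}$, and the claim follows.

Call $(P_{1},\dots,P_{k})\in Z^{k}$ \emph{triangular} if, for each $i$, some angle of $P_{i}$ is outside the $\QH$-span of $1$ and the angles of $P_{1},\dots,P_{i-1}$. Choose a $\QH$-linear functional that vanishes on this span but not on that angle. After clearing denominators, its values on the $2k$ angles form a vector $w_{i}\in(\Z^{2})^{k}$ that is allowed in Lemma \ref{equi}. The first $i-1$ blocks of $w_{i}$ are zero, and the $i$-th block is not.

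Let $b:(\R/\Z)^{2}\to[0,1]$ have a moderate Lipschitz constant, equal $1$ on the image of the strip, and vanish outside the image of the relaxed strip. Apply Lemma \ref{equi} to $b\otimes\dots\otimes b$, and integrate over $t_{k},t_{k-1},\dots,t_{1}$ in this order. By the claim, each integration contributes at most $H^{-2}$. Hence all the points of a triangular tuple lie in the strip with probability at most $H^{-3k/2}$.

Fix a standard $n$. There are at most $H^{A}$ strips with $B\leq n$, $\deg p\leq n$ and coefficients of height at most $H^{n}$, where $A$ is a standard integer. Put $k=2A+2$. For each of these strips and each $k$-tuple in $Z$, consider the event that the whole tuple lies in the strip. Take the union of those events that have probability at most $H^{-3k/2}$. It is internal, and its probability is at most $H^{A+k-3k/2}=1/H$. Outside it, none of these strips contains a triangular $k$-tuple. This gives (b).
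\end{proof}

We fix such a conjugate. All elements of $F$ are moderate, by (a) applied to their inverses. Hence so are all elements of the algebraic closure $\overline{F}\subset\C$. Therefore
\begin{equation}\label{exact}
\text{every nonzero element of }\overline{F}\text{ is moderate and non-negligible.}
\end{equation}
In particular, $\overline{F}$ embeds in $\mathbb{K}$.

\subsection{Covering by discs}\label{discs}

Let $S'$ be the union of $S$ and the critical points of $u$. Then $|S'|\ll\chi$. On $X\setminus S'$, the function $x$ is a local coordinate and $|dx|$ is a flat metric. We identify a disc embedded in $X\setminus S'$ with its image in the $x$-plane.

\begin{lem}\label{cover}
There is a family of $\ll\chi\log^{2}H$ embedded discs $D$, centered at points of $Z$, with the following properties.
\begin{enumerate}
\item[(i)] On each $D$, the branches of $x$ and $y$ whose values at the center lie in $[0,1)$ are holomorphic and $\ll d$.
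\item[(ii)] Each point of $X$ lies in $\ll1$ of the discs.
\item[(iii)] All but $\ll\chi$ points of $Z$ lie in one of the \emph{cores} $\frac{1}{100}D$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho(P)$ be the largest radius of an embedded open disc centered at $P\in X\setminus S'$. The function $\rho$ is $1$-Lipschitz. It is at most $d$, since $u$ has degree at most $d$. For $P\in Z\setminus S'$, maximality leaves two possibilities.
\begin{itemize}
\item[(A)] A segment of length $\rho(P)$ joins $P$ to a point $c\in S'$ with $u(c)\neq0,\infty$.
\item[(B)] The closed disc is immersed in $X\setminus S'$, and two of its points are identified. These differ by an integer $n\neq0$. By analytic continuation, $x(P)-n/2$ and $x(P)+n/2$ are also identified. So $P$ lies on a closed horizontal line of length at most $2\rho(P)$, and $\rho(P)\geq1/2$.
\end{itemize}
In case (A), let $w=x(P)-x(c)$ along the segment. Then $\im w$ depends only on $c$. Given $c$ and $w$, there are $e_{c}$ possible segments, where $e_{c}$ is the local degree of $u$ at $c$. Counting the zeros of $dx$ gives $\sum_{c}e_{c}\ll\chi$.

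If $\rho(P)\leq\delta$, we are in case (A). By (\ref{exact}), the angle $x(P)$, and hence $w$, is then determined by $c$. So there are $\ll\chi$ such points. Discard them, together with $Z\cap S'$.

Among the remaining points, choose a maximal set $\mathcal{P}$ whose discs of radius $10^{-4}\rho(P)$ are disjoint. Take the discs $D$ of radius $\rho(P)/4$ centered at the points $P\in\mathcal{P}$. Property (i) follows from Lemma \ref{basic}(iv). Property (iii) follows from maximality and the Lipschitz property. If $P'\in D$, then $\rho(P)$ is comparable to $\rho(P')$, and $P$ is within $\rho(P')/3$ of $P'$. Comparing areas in the embedded disc around $P'$ gives (ii).

It remains to count $\mathcal{P}$. In case (A), fix $c$ and a dyadic range $R\leq|w|\leq2R$. Cover the possible values of $w$ by $\ll1$ horizontal intervals of length $10^{-5}R$. Over each interval, the segments from $c$ form $e_{c}$ continuous families. If $P$ and $P'$ belong to the same family, the segment from $c$ to $P'$ runs inside the maximal disc around $P$. So $P$ and $P'$ are within $10^{-5}R$ of each other, and they cannot be distinct points of $\mathcal{P}$. There are $\ll\log^{2}H$ dyadic ranges between $\delta$ and $d$. Thus case (A) gives $\ll\chi\log^{2}H$ points.

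In case (B), each closed line carries $\ll1$ points of $\mathcal{P}$. If there are $k$ such lines, they cut $X$ into at least $k-g+1$ pieces. Since $|u|=1$ on the lines, each piece contains a point of $S$. Hence $k\ll\chi$.
\end{proof}

\subsection{Rich discs}\label{rich}

Let $D$ be one of these discs, and let $r$ be its radius. We identify each point of $Z\cap D$ with $(x,y)\in F^{2}$. Distinct points have distinct real abscissae. So if $D$ contains two of them, then $r$ is non-negligible by (\ref{exact}).

Heights are now available only for the coordinates of the points in a basis over $\QH$. As in \cite{PW,Pi}, we therefore apply the determinant method in higher dimension, on a subvariety of least dimension.

\begin{lem}\label{det}
If the core of $D$ contains a large set $\mathcal{A}\subseteq Z$, then a large subset of $\mathcal{A}$ lies on a plane algebraic curve of standard degree.
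\end{lem}

\begin{proof}
Suppose not. Replace $y(x)$ by $(y(x)+\overline{y(\bar{x})})/2$. This changes nothing on $\mathcal{A}$, and it makes $y$ real on the real axis. Choose a small standard $\eta>0$ and put $\kappa=H^{-\eta}$. After passing to a large subset, we may assume that $\mathcal{A}$ lies in a disc $\Delta$ of radius $\kappa r$ with real center in the core.

\emph{Step 1: the points lie in a strip.} Suppose that $y''$ is negligible at infinitely many points of $\mathcal{A}$. Interpolate $y''$ at $J$ of them, where $J$ is standard. The interpolating polynomial is negligible on $\Delta$, because the differences of the nodes are non-negligible. The error on $\Delta$ is $\ll H^{C}\kappa^{J}$, with $C$ independent of $J$. Hence $y''$ is negligible on $\Delta$. Any three points of $\mathcal{A}$ then span a triangle of negligible area, and they are collinear by (\ref{exact}). This contradicts our assumption.

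So we may remove a standard finite number of points and assume that $y''$ is non-negligible on $\mathcal{A}$. Choose a standard integer $B\geq1$ such that $|x|,|y|,|y'|\leq H^{B}/2$ and $|y''|\geq2H^{-B}$ on $\mathcal{A}$. A Taylor polynomial of sufficiently large standard degree approximates $y$, $y'$ and $y''$ within $H^{-11B}$ on $\Delta$. Rounding its coefficients into $\QH$, we obtain a strip that contains $\mathcal{A}$.

\emph{Step 2: rational coordinates.} By Proposition \ref{generic}(b), the coordinates of the points of $\mathcal{A}$ span a finite-dimensional space over $\QH$. Expanding them in a basis gives
\[
(x(P),y(P))=(L_{1}(a(P)),L_{2}(a(P))),\qquad a(P)\in\QH^{e},
\]
where $e$ is standard and $L_{1},L_{2}$ are linear forms over $F$. The map $P\mapsto a(P)$ is internal, since $a(P)$ is the rational expansion of least height. By uniformity, all these heights are at most $H^{C}$.

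Choose an irreducible $\QH$-variety $W\subseteq\mathbb{A}^{e}$, of least dimension $w$, that contains $a(P)$ for a large set of $P$. Shrink $\mathcal{A}$ to this set. By minimality, the points $a(P)$ are Zariski dense in $W$. In particular, $W$ is absolutely irreducible. The forms $L_{1}$ and $L_{2}$ are algebraically independent on $W$, because $\mathcal{A}$ lies on no curve. Extend them by coordinate functions to a transcendence basis
\[
\xi=(\xi_{1},\dots,\xi_{w}),\qquad\xi_{1}=L_{1},\quad\xi_{2}=L_{2}.
\]
There is a nonzero polynomial $q$ over $F$ such that $\xi:W\to\mathbb{A}^{w}$ is finite and surjective over $\{q\neq0\}$. Normalize its largest coefficient to be $1$. Its standard part $q_{0}$ is then a nonzero polynomial.

Each coordinate on $W$ satisfies a monic equation over $F[\xi,1/q]$. It follows that every standard point with $q_{0}\neq0$ lifts to a point $b\in W(\C)$ with $\|b\|\leq H^{C}$. Here $C$ does not depend on the point.

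\emph{Step 3: two determinants.} Let $j$ be a large standard integer. In this step, the exponents $C$ and $c>0$ do not depend on $j$. Choose a basis of monomials for the polynomial functions of degree at most $j$ on $W$. Its size $n$ is at most $Cj^{w}$. By density, there are points $a_{1},\dots,a_{n}$ among the $a(P)$ at which the evaluation matrix $M_{a}$ of this basis is invertible. Clearing denominators gives $|\det M_{a}|\geq H^{-Cjn}$.

There are $n'\leq n$ monomials $\xi^{\alpha}$ with $|\alpha|\leq j$. Choose $n'$ standard points with $q_{0}\neq0$ at which their evaluation determinant is nonzero, and lift them to $b_{1},\dots,b_{n'}$ as above. Then $\det(\xi^{\alpha}(b_{l}))$ is a nonzero standard number. Let $M_{b}$ be the evaluation matrix of our basis at the $b_{l}$. We have
\[
(\xi^{\alpha}(b_{l}))_{l,\alpha}=M_{b}M_{a}^{-1}\,(\xi^{\alpha}(a_{i}))_{i,\alpha}.
\]
By Cramer's rule, the maximal minors of $M_{b}M_{a}^{-1}$ are at most $H^{Cjn}$.

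To bound a maximal minor of $(\xi^{\alpha}(a_{i}))$, group its columns according to $(\alpha_{3},\dots,\alpha_{w})$, and use the Laplace expansion. Consider a group of $\ell$ columns. After removing a common factor from each row, its entries are values on $\Delta$ of functions $x^{\alpha_{1}}y(x)^{\alpha_{2}}$, and these functions are at most $H^{Cj}$ on $D$. By Taylor expansion, each $\ell\times\ell$ minor of the group is at most $H^{Cj\ell}\kappa^{\ell(\ell-1)/2}$. At least $cj^{w-2}$ groups have $\ell\geq j^{2}/8$. The Cauchy--Binet formula now gives
\[
1\ll|\det(\xi^{\alpha}(b_{l}))|\leq H^{Cj^{w+1}}\kappa^{cj^{w+2}}.
\]
This is false for large $j$.
\end{proof}

\begin{defn}
A disc $D$ is \emph{rich} if its core contains at least $H^{\eps/2}$ points of $Z$.
\end{defn}

\begin{prop}\label{curve}
There is a standard $J$ with the following property. For each rich disc $D$ there is an absolutely irreducible $Q\in F[T_{1},T_{2}]$, of degree at most $J$, that vanishes at every point of $Z$ in the core. The function $f(x)=Q(x,y(x))$ is not identically zero, and $f^{(i)}/\delta^{2}$ is negligible on $\frac{1}{3}D$ for every standard $i\geq0$.
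\end{prop}

\begin{proof}
By Lemma \ref{det}, some irreducible curve $Q=0$ of standard degree contains a large set of the points. By B\'ezout's theorem it is determined by $(\deg Q)^{2}+1$ of them, so it is defined over $F$. The function $f$ is moderate on $D$, and it is nonzero by Lemma \ref{basic}(iii). It has at least $H^{c}$ zeros in the core, for some standard $c>0$. Dividing by the Blaschke factors of these zeros gives $|f|\leq\exp(-H^{c}/2)$ on $\frac{1}{2}D$. The bounds on the derivatives follow from Cauchy's estimates.

By (\ref{exact}), $Q$ now vanishes at every point of $Z$ in the core. So $\deg Q$ is the least degree of a curve through all these points. This is an internal function of $D$, and $J$ exists by uniformity.
\end{proof}

We normalize each $Q$ so that one of its coefficients is $1$. It remains to count the zeros of the functions $f$. A single $f$ may have many zeros, so the count has to be made for all the rich discs together.

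\subsection{The case $\deg Q=1$}\label{lines}

\begin{prop}\label{linear}
The cores of the rich discs with $\deg Q=1$ contain $\ll\chi\log^{3}H$ points of $Z$ in total.
\end{prop}

The line $Q=0$ is not vertical, so we may take $f=y-ax-b$ with $a,b\in F$. Then $f'=\gamma-a$. Let $U=\{t\in\C:|t-a|<\delta\}$, and let $\Omega$ be the component of $\gamma^{-1}(U)$ that contains $\frac{1}{3}D$. By (\ref{exact}), distinct slopes $a$ give disjoint discs $U$.

\begin{lem}\label{extend}
The function $f$ extends to a single-valued holomorphic function on $\Omega$, with $|f|\leq H^{C}\delta$. All the rich discs that give the same $\Omega$ give the same extension.
\end{lem}

\begin{proof}
Call a path $\Gamma\subset\Omega\setminus S$ \emph{straight} if $\gamma$ maps it injectively onto a segment. We first show that
\begin{equation}\label{straight}
\int_{\Gamma}|d\re x|\leq H^{C},\qquad\int_{\Gamma}|\gamma-a|\,|dx|\leq H^{C}\delta.
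\end{equation}
The image of $(\gamma,u)$ is a plane curve of moderate degree. Consider its points at which $\gamma$ lies on a given real line, and $u$ lies on a given real line through $0$ or on a given circle centered at $0$. Except for finitely many choices of the second line or the circle, they form a finite real algebraic set. This set has moderate cardinality by Milnor's bound \cite{Mi}. Integrating over the lines through $0$ gives the first inequality. Integrating also over the circles shows that
\begin{equation}\label{window}
\text{the part of }\Gamma\text{ where }\im x\text{ lies in a given unit interval has length at most }H^{C}.
\end{equation}

Let $\tau(P)$ be the distance from $\im x(P)$ to the set $\{\im x(c):c\in S',\ u(c)\neq0,\infty\}$. This set has $\ll\chi$ elements. It is nonempty, since otherwise $X\setminus S\simeq\C^{\times}$. Put $\tau_{0}=d\log(1/\delta)$. By (\ref{window}), the part of $\Gamma$ where $\tau\leq\tau_{0}$ has moderate length, so it satisfies (\ref{straight}).

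Suppose that $P\in\Gamma$ has $\tau(P)\geq\tau_{0}$. The function $u$ is an unramified covering over the annulus $|\im x-\im x(P)|<\tau(P)$. Hence $y$ is holomorphic on the corresponding band of the $x$-plane, and $y(x+n_{1})=y(x)+n_{2}$ for integers $n_{1},n_{2}$ with $1\leq n_{1}\leq d$. The function $\gamma$ has period $n_{1}$ and mean value $n_{2}/n_{1}$. By Lemma \ref{basic}(iv), it is $\ll d$ at distance at least $1/2$ from the boundary of the band. Its Fourier expansion gives
\[
|\gamma(P)-n_{2}/n_{1}|\ll d^{2}e^{-2\pi\tau(P)/d}.
\]
So $a-n_{2}/n_{1}$ is a negligible element of $F$, and $a=n_{2}/n_{1}$. Summing the last estimate over unit intervals, with the help of (\ref{window}), completes the proof of (\ref{straight}).

Let $\mathcal{T}\subset U$ consist of the critical values of $\gamma$ and the points of $\gamma(S)$ that lie in $U$. Put $\Omega^{\circ}=\Omega\setminus\gamma^{-1}(\mathcal{T})$. Choose a general $t_{0}\in U$, and cut $U$ along the rays that start at the points of $\mathcal{T}$ and point away from $t_{0}$. What remains is star-shaped. Its preimage in $\Omega$ consists of $k_{\Omega}\leq\chi$ sheets, each with a marked point over $t_{0}$. Every point of a sheet is joined to its marked point by one straight path. The marked points of two sheets that are adjacent along a cut are joined by two straight paths. Therefore any two points of $\Omega^{\circ}$ are joined by $\ll\chi$ straight paths, and $\pi_{1}(\Omega^{\circ})$ is generated by loops made of $\ll\chi$ straight paths.

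Along such a loop, $(x,y)$ changes by some $(n_{1},n_{2})\in\Z^{2}$. By (\ref{straight}), $n_{1}$ is moderate and $n_{2}-an_{1}$ is negligible. So $n_{2}$ is moderate too, and $n_{2}-an_{1}=0$ by (\ref{exact}). Thus $f$ is single-valued on $\Omega^{\circ}$. It is at most $H^{C}\delta$ by (\ref{straight}), so it extends to $\Omega$.

Finally, two extensions that come from different discs differ by a negligible constant $n_{2}-an_{1}+b-b'$, where $n_{1}$ and $n_{2}$ are integers and $n_{1}$ is moderate. This constant vanishes for the same reason.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
With $C$ as in Lemma \ref{extend}, put $\Phi=(\gamma-a,\,H^{-C-1}f)$ on $\Omega$. Let $\Delta$ be the core of $D$. Condition (a) of Lemma \ref{jensen} is clear. By Lemma \ref{lambda}, we can choose $\lambda\in[1,2]^{2}$ so that condition (b) holds for all the discs.

By Rouch\'e's theorem, $G=\lambda\cdot\Phi$ takes every value of modulus at most $\delta/4$ exactly $k_{\Omega}$ times on $\Omega$. Since $|G|\leq\delta^{2}$ on $10\Delta$, condition (c) holds as well. Hence
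\[
N(f,\Delta)\ll\log H+N(G,2\Delta).
\]
If $k_{\Omega}=1$, the last term is at most $1$. The function $\gamma$ has $\ll\chi$ critical points, so Lemma \ref{RH} gives
\[
\sum_{k_{\Omega}\geq2}k_{\Omega}\leq2\sum_{\Omega}(k_{\Omega}-1)\ll\chi.
\]
The function $G$ depends only on $\Omega$, and each of its zeros lies in $\ll1$ discs. Summing over the $\ll\chi\log^{2}H$ discs gives the result.
\end{proof}

\subsection{The case $\deg Q\geq2$}\label{nonlinear}

\begin{prop}\label{higher}
For each $j$ with $2\leq j\leq J$, the cores of the rich discs with $\deg Q=j$ contain $\ll\chi\log^{4}H$ points of $Z$ in total.
\end{prop}

The osculating curve of degree $j$ will take the place of the slope $\gamma$. It is multivalued on $X$, because the monodromy of $(x,y)$ translates it. We therefore describe it by a marked point, which moves by integers, and by its shape around that point, which does not move.

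\begin{proof}
Let $\mathcal{V}$ be the space of polynomials of degree at most $j$ in $T_{1},T_{2}$, and let $n=\dim\mathcal{V}$.

\emph{Step 1: coordinates on the space of curves.} The Gauss map of each curve $Q=0$ is nonconstant. So all but $\ll1$ slopes occur at a smooth affine point of nonzero curvature. There are $\ll H\log^{2}H$ discs. Hence there is a moderate integer $\beta$ such that every one of our curves has such a point $A_{Q}$ with slope $\beta$.

To a vector $z=(A_{1},A_{2},(c_{\alpha})_{2\leq|\alpha|\leq j})\in\C^{n-1}$, associate the class in $\mathbb{P}(\mathcal{V})$ of
\begin{equation}\label{normal}
(T_{2}-A_{2})-\beta(T_{1}-A_{1})+\sum_{2\leq|\alpha|\leq j}c_{\alpha}(T_{1}-A_{1})^{\alpha_{1}}(T_{2}-A_{2})^{\alpha_{2}}.
\end{equation}
The class of $Q$ comes from a vector $z_{Q}\in\overline{F}^{\,n-1}$ with $(A_{1},A_{2})=A_{Q}$. Since the curvature is nonzero, $A_{Q}$ is a simple solution of
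\begin{equation}\label{system}
\Psi=(\partial_{1}+\beta\partial_{2})\Psi=0
\end{equation}
for $\Psi=Q$. So our map $\C^{n-1}\to\mathbb{P}(\mathcal{V})$ is a local isomorphism at $z_{Q}$.

Let $\mathcal{V}_{0}\subset\mathcal{V}$ be the hyperplane on which the coefficient used to normalize $Q$ vanishes. Use $Q+\mathcal{V}_{0}$ as an affine chart of $\mathbb{P}(\mathcal{V})$. The Jacobian at $z_{Q}$ is a nonzero element of $\overline{F}$, so it is non-negligible. By the inverse function theorem, there is a holomorphic inverse $\Psi\mapsto z(\Psi)$ on a ball of non-negligible radius around $Q$, and on this ball
\begin{equation}\label{bilip}
H^{-C}\|\Psi-Q\|\leq\|z(\Psi)-z_{Q}\|\leq H^{C}\|\Psi-Q\|.
\end{equation}

\emph{Step 2: the osculating curve.} For $x\in\frac{1}{3}D$, consider the linear map
\[
M(x):\mathcal{V}_{0}\to\C^{n-1},\qquad\Psi\mapsto\Big(\frac{d^{i}}{dx^{i}}\Psi(x,y(x))\Big)_{0\leq i\leq n-2}.
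\]
Its matrix in the monomial basis is moderate. If the graph of $y$ is replaced by the curve $Q=0$, its determinant becomes a Wronskian $W_{Q}$. This is a rational function on that curve, regular where $\partial_{2}Q\neq0$. It is nonzero, because $Q$ is irreducible of degree $j$ and so $\mathcal{V}_{0}$ embeds in the function field. Let $E_{Q}\subset\overline{F}$ be the set of abscissae of the points of the curve at which $\partial_{2}Q=0$ or $W_{Q}=0$. Then $|E_{Q}|\ll1$.

We claim that $\det M(x)$ is non-negligible when $x$ is at non-negligible distance from $E_{Q}$. Indeed, $f,\dots,f^{(n-2)}$ are negligible. So the images of $x,y,y',\dots,y^{(n-2)}$ in $\mathbb{K}$ satisfy the equation $Q=0$ and its first $n-2$ total derivatives. As the abscissa is not in $E_{Q}$, they form the jet of the curve $Q=0$ at a point where $\partial_{2}Q\neq0$ and $W_{Q}\neq0$. The image of $\det M(x)$ in $\mathbb{K}$ is this value of $W_{Q}$, which proves the claim.

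For such $x$, put
\[
\Psi_{x}=Q-M(x)^{-1}\big(f(x),\dots,f^{(n-2)}(x)\big),\qquad\Phi(x)=z(\Psi_{x})-z_{Q}.
\]
Up to a scalar, $\Psi_{x}$ is the only nonzero element of $\mathcal{V}$ that vanishes to order at least $n-1$ along the graph of $y$ at $x$. By the claim and (\ref{bilip}),
\begin{equation}\label{compare}
H^{-C}\max_{i\leq n-2}|f^{(i)}|\leq\|\Phi\|\leq H^{C}\max_{i\leq n-2}|f^{(i)}|.
\end{equation}

Only $\ll1$ points of $Z$ in the core have their abscissa in $E_{Q}$. The others are at non-negligible distance from $E_{Q}$, by (\ref{exact}). Around each of them, take the disc of radius $\frac{1}{100}\min(r,\operatorname{dist}(x,E_{Q}))$, where $r$ is the radius of $D$. Only $\ll\log H$ dyadic sizes occur, so $\ll\log H$ of these discs cover all the points. We call the chosen discs $\Delta$ the \emph{pieces} of $D$. For each piece, $\Phi$ is holomorphic on $10\Delta$ and satisfies (\ref{compare}) there. This is condition (a) of Lemma \ref{jensen}. In total there are $\ll\chi\log^{3}H$ pieces.

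\emph{Step 3: one global function.} The translated polynomial $\Psi_{x}(x+T_{1},y(x)+T_{2})$ vanishes to order at least $n-1$ on the germ
\[
t\mapsto\Big(t,\ \sum_{i\geq1}y^{(i)}(x)\,t^{i}/i!\Big).
\]
By Cramer's rule and Lemma \ref{basic}(ii), it is proportional to a polynomial $\Psi^{0}$ whose coefficients are rational functions of degree $\ll\chi$ on $X$. This polynomial does not depend on the piece. Write
\[
z(\Psi_{x})=(x+B_{1},\ y+B_{2},\ (c_{\alpha})).
\]
Then $(B_{1},B_{2})$ is a simple solution of (\ref{system}) for $\Psi=\Psi^{0}$. By (\ref{normal}), the $c_{\alpha}$ are ratios of Taylor coefficients of $\Psi^{0}$ at this solution.

For $\Psi=\Psi^{0}$, the equations (\ref{system}) define two divisors on $X\times\mathbb{P}^{2}$. They have degree $\ll\chi$ along $X$ and degree at most $j$ along $\mathbb{P}^{2}$. Each disc $10\Delta$ lifts to a one-dimensional component of their intersection. Let $Y$ be the normalization of such a component. By B\'ezout's theorem, there are $\ll1$ curves $Y$, each has degree $\ll1$ over $X$, and $B_{1},B_{2}$ have degree $\ll\chi$ on $Y$. The $c_{\alpha}$ then have degree $\ll\chi$ too. The function field of $Y$ is generated over that of $X$ by a linear combination of $B_{1}$ and $B_{2}$. So $Y$ has genus $\ll\chi$, by Castelnuovo's inequality \cite[Theorem 3.11.3]{St}.

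Choose $\lambda$ at random as in Lemma \ref{lambda}, with $\lambda_{2}\in i[1,2]$ and all other entries in $[1,2]$. On each $Y$, put
\[
h=\lambda_{1}(x+B_{1})+\lambda_{2}(y+B_{2})+\sum_{\alpha}\lambda_{\alpha}c_{\alpha}.
\]
Then $dh$ is a meromorphic differential with periods in the lattice $\Lambda=\lambda_{1}\Z+\lambda_{2}\Z$. It has $\ll\chi$ poles, counted with multiplicity. So it has $\ll\chi$ zeros, unless it vanishes identically. On the lift of $10\Delta$ we have
\[
G:=\lambda\cdot\Phi=h-\lambda\cdot z_{Q}.
\]

\emph{Step 4: the count.} For any two of our curves $Q,Q'$ and any moderate integers $n_{1},n_{2}$, the vector $z_{Q}-z_{Q'}-(n_{1},n_{2},0,\dots,0)$ is zero or has non-negligible norm, by (\ref{exact}). The $z_{Q}$ are moderate, so only moderately many pairs $(n_{1},n_{2})$ can bring the two values $\lambda\cdot z_{Q}$ and $\lambda\cdot z_{Q'}$ within $2\delta$ of each other modulo $\Lambda$. By Lemma \ref{lambda}, we can therefore fix $\lambda$ with two properties. First, condition (b) of Lemma \ref{jensen} holds for all the pieces. Second, the discs of radius $\delta$ around the points $\lambda\cdot z_{Q}\in\C/\Lambda$ are pairwise equal or disjoint.

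If $dh=0$ on $Y$, then $G$ is constant on each piece that lifts to $Y$. This constant is nonzero by condition (b), so $N(G,2\Delta)=0$.

Otherwise, apply Lemma \ref{RH} to $h$ and these discs. By (\ref{compare}) and Proposition \ref{curve}, we have $|G|<\delta$ on $10\Delta$. So the lift of $10\Delta$ lies in a single component $\Omega$, and $G$ takes each value at most $k_{\Omega}\ll\chi$ times. This is condition (c). The zeros of $G$ are among the $k_{\Omega}$ points of $\Omega$ that lie over the center of the disc. If $k_{\Omega}=1$, then $N(G,2\Delta)\leq1$. The components with $k_{\Omega}\geq2$ satisfy $\sum k_{\Omega}\ll\chi$, and each point of $Y$ lies in $\ll\log H$ of the lifted discs $2\Delta$.

Lemma \ref{jensen} now gives
\[
\sum_{\Delta}N(f,\Delta)\ll\sum_{\Delta}\big(\log H+N(G,2\Delta)\big)\ll\chi\log^{4}H.
\]
The points with abscissa in $E_{Q}$ add only $\ll\chi\log^{2}H$.
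\end{proof}

\subsection{Conclusion}

Each point of $Z$ belongs to at least one of three classes.
\begin{itemize}
\item It lies in no core. There are $\ll\chi$ such points, by Lemma \ref{cover}.
\item It lies in the core of a disc that is not rich. There are $\ll\chi H^{\eps/2}\log^{2}H$ such points.
\item It lies in the core of a rich disc. There are $\ll\chi\log^{4}H$ such points, by Propositions \ref{linear} and \ref{higher}.
\end{itemize}
Since $H$ is infinite, the total is less than $\chi H^{\eps}$. This contradicts (\ref{contra}), and proves Proposition \ref{weak} and Theorem \ref{main}. \qed

\section{Proofs of Theorems \ref{curves} and \ref{gcd}}\label{apps}

We return to the standard complex numbers.

\begin{proof}[Proof of Theorem \ref{curves}]
A translate of a subtorus that is not a torsion coset has no torsion points. If $\mathcal{C}$ is not such a translate, then two of the coordinate functions form an admissible pair on the normalization of its closure in $\mathbb{P}^{n}$. They have degree at most $d$. Their zeros and poles lie on three hyperplanes, so $\chi\leq2g-2+3d$. Theorem \ref{main} gives the first assertion.

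If $\mathcal{C}$ is defined over $k$, a torsion point of order $N$ has at least $|(\Z/N\Z)^{\times}|/[k:\Q]$ conjugates on $\mathcal{C}$. Since $|(\Z/N\Z)^{\times}|\gg_{\eps}N^{1-\eps}$, the second assertion follows from the first.
\end{proof}

The rational curve $T_{2}=T_{1}^{N}+T_{1}-1$ has degree $N$ and passes through a torsion point of order $N$. So the exponent in the second assertion is also optimal.

\begin{proof}[Proof of Theorem \ref{gcd}]
Put
\[
E=\sum_{P\in Z(u,v)}\big(1+\ord_{P}(du/u)\big)\,P.
\]
A common zero $P$ of $u^{a}-1$ and $v^{b}-1$ lies in $Z(u,v)$, and there $\ord_{P}(u^{a}-1)=1+\ord_{P}(du/u)$. Moreover, $\deg E\leq|Z(u,v)|+\chi$. So the first assertion follows from Theorem \ref{main}.

If $(f_{1},f_{2})$ is admissible on $\mathbb{P}^{1}$, then $\chi\leq2d-1$, and we take the monic polynomial whose divisor of zeros is $E$. Otherwise some nontrivial product $f_{1}^{k}f_{2}^{l}$ is constant. This constant is not a root of unity, by multiplicative independence. In that case all the greatest common divisors are $1$.
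\end{proof}

\end{document}
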